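\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
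\newcommand{\gr}{\mathrm{gr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\title[Algebraic K-theory of arbitrary Morava K-theories]{Algebraic K-theory of arbitrary Morava K-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the redshift, Lichtenbaum--Quillen and telescope conjectures for the algebraic K-theory of every Morava K-theory, allowing any prime, height $n$, even period, perfect residue field and $\bE_1$-structure. The Lichtenbaum--Quillen property is obtained in its optimal range: $p$-local K-theory is the connective cover of its $L_{n+1}$-localization. We deduce redshift for even $\bE_2$-rings with regular homotopy rings. The proofs use no syntomic cohomology.
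\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the algebraic K-theory of ring spectra whose homotopy is a graded field $k[u^{\pm1}]$. These include the $(2p^n-2)$-periodic Morava K-theories $K(n)$, and also the residue fields of Lubin--Tate theories with any of their many multiplications. For $K(n)$, Angelini-Knoll, Hahn and Wilson \cite{AHW} settled the main qualitative questions by computing syntomic cohomology, and they proposed the $2$-periodic case as a further problem.

In the $2$-periodic case, topological Hochschild homology already depends on the multiplication \cite{BL,Ang08}, so one cannot expect a single computation to cover all forms. We give arguments that are insensitive to the multiplication. They also give a sharper result for $K(n)$ itself.

\subsection{Three questions}

Fix a prime $p$. A spectrum has \emph{height $n$} if it is not $T(n)$-acyclic but is $T(m)$-acyclic for all $m>n$. For an $\bE_1$-ring $R$ of height $n$, the program of Ausoni and Rognes \cite{AR08} leads to the following questions.

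\begin{quest}[Redshift]
Does $\K(R)$ have height $n+1$?
\end{quest}

\begin{quest}[Lichtenbaum--Quillen]\label{q:LQ}
Is $\K(R)_{(p)}\to L_{n+1}^f\K(R)$ an isomorphism on homotopy groups in large degrees? If so, from which degree on?
\end{quest}

\begin{quest}[Telescope]
Is $L_{n+1}^f\K(R)\to L_{n+1}\K(R)$ an equivalence?
\end{quest}

The height of $\K(R)$ is always at most $n+1$ \cite{CMNN,LMMT}, and equality holds for $\bE_\infty$-rings \cite{BSY}. The third question can have a negative answer \cite{BHLS}. All three have positive answers for $\bE_1$-$\MU$-algebra forms of $\BP\langle n\rangle$, by work of Angelini-Knoll \cite{AK} extending that of Hahn and Wilson \cite{HW22}.

For Morava K-theory, the first results are the height one calculations of \cite{AR12}. The paper \cite{AHW} answers all three questions positively for every $\bE_1$-form of $K(n)$, without giving a range in Question~\ref{q:LQ}. It also proves redshift after extending scalars to a perfect field, and notes that root adjunction \cite{ABM} then covers certain special $2$-periodic forms. More recently, Angelini-Knoll and Bay{\i}nd{\i}r \cite{AKB} obtained parity and cardinality results for the K-groups of $\bE_1$-rings with homotopy $k[u]$. Those results hold equally for rings of positive height and for $\bF_p$-algebras, so they do not by themselves detect height.

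\subsection{Detailed results}

\begin{defin}\label{def:morava}
Let $n\ge1$ and let $k$ be a perfect field of characteristic $p$. A \emph{Morava K-theory of height $n$ over $k$} is an $\bE_1$-ring $D$ with $L_{T(n)}D\neq0$ and an isomorphism of graded rings
\[
\pi_*D\cong k[u^{\pm1}],\qquad |u|=2d>0 .
\]
We fix such a $D$ throughout, and write $A=\tau_{\ge0}D$ and $W=W(k)$.
\end{defin}

No algebra structure over $\MU$ or over a Lubin--Tate theory is assumed.

\begin{thmx}[Redshift]\label{thm:A}
The spectrum $\K(D)$ has height $n+1$.
\end{thmx}

\begin{thmx}[Sharp Lichtenbaum--Quillen]\label{thm:B}
The localization map induces an equivalence
\[
\K(D)_{(p)}\simeq\tau_{\ge0}L_{n+1}^f\K(D),
\]
and $\pi_{-1}L_{n+1}^f\K(D)\cong H^1_{\textup{\'et}}(k;\bQ_p/\bZ_p)$. If $k$ is finite, then $\TC(A)$ is an fp spectrum of type exactly $n+1$ in the sense of \cite{MR}.
\end{thmx}

For finite $k$ the group in degree $-1$ is $\bQ_p/\bZ_p$, so the range cannot be improved. In general this group is the $p$-primary Brauer group of a complete discretely valued field with residue field $k$.

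\begin{thmx}[Telescope]\label{thm:C}
For every $m\ge0$, the map $L_m^f\K(D)\to L_m\K(D)$ is an equivalence.
\end{thmx}

It is asked in \cite{AHW} whether Morava K-theories are algebras over a large class of $\bE_2$-rings, since every such ring inherits a lower bound on the height of its K-theory. We determine this class. Call an even $\bE_2$-ring $R$ \emph{regular at height $n$} if there is a homogeneous prime $\mathfrak p\subset\pi_*R$, containing $I_n=(p,v_1,\dots,v_{n-1})$ but not $v_n$, which is generated by a finite homogeneous regular sequence after localizing at $\mathfrak p$.

\begin{thmx}[Redshift for regular $\bE_2$-rings]\label{thm:D}
For an $\bE_2$-ring $R$ and $n\ge1$, the following are equivalent:
\begin{enumerate}
\item some Morava K-theory of height $n$ is an $\bE_1$-$R$-algebra;
\item $R$ has an $\bE_2$-map to an even $\bE_2$-ring that is regular at height $n$.
\end{enumerate}
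They imply $L_{T(n+1)}\K(R)\ne0$. In particular, if $R$ is an even $\bE_2$-ring of height $n$ and $\pi_*R$ is regular Noetherian, then $\K(R)$ has height $n+1$.
\end{thmx}

\begin{remark}[Method]
The Whitehead filtration of the periodic ring $D$ gives a filtration $(X_a)_{a\in\bZ}$ of $\THH(D)$. For Theorem~\ref{thm:B} we let $a$ tend to $-\infty$ \emph{after} forming fixed points and Tate constructions. This produces an $L_{n+1}^f$-local spectrum that differs from $\TC(X_0)$ only in negative degrees.

For Theorem~\ref{thm:A} we do not construct a $v_{n+1}$-periodic class. If redshift failed, the homotopy of $\TC(A)$ with coefficients in a type $n$ complex would be eventually periodic. We show instead that it grows without bound. The source of the growth is that the center of $D$ has Krull dimension $n$.
\end{remark}

\begin{remark}[Earlier ideas]
Filtering $\THH$ to control the Frobenius, and dividing $v_{n+1}$ by $t$, come from \cite{AR02,HW22}. Our descent along $\bS\to\BP$ is an elementary substitute for the vanishing lines of \cite{HRW,AHW}. The oddness of relative $\TC^-$ and $\TP$ is due to \cite{AKB}. The spectrum $X_0$ plays the role of logarithmic $\THH$, for which residue sequences appear in \cite{RSS,Lun}. Our computation of the center extends Angeltveit's \cite{Ang08}. Comparing filtered $\TC$ with homotopy orbits in a range goes back to Brun \cite{Bru}. At height one there is a $K(1)$-local comparison of this kind \cite{DR}, which is applied to $K(1)$ in \cite{AKB}.
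\end{remark}

\begin{remark}[What is not proved]
We do not extend the explicit syntomic calculation of \cite{AHW} to all forms. We also do not decide whether the unit of $L_{T(n+1)}\K(D)$ is always nonzero.
\end{remark}

\subsection{Conventions}
K-theory is connective, $\TC$ is $p$-complete, and $\MU$ and finite complexes are $p$-local. We write $\dim V$ for the dimension of the top cell of a finite complex $V$, and $\bS_W$ for the spherical Witt vectors \cite[Example~5.2.7]{Ell}. A spectrum is \emph{even} or \emph{odd} if its homotopy is concentrated in degrees of that parity.

We often use the \emph{ghost lemma}. Suppose $r$ composable maps respect filtrations with $r$ layers, and each map is zero on $\pi_i$ of every layer. Then their composite is zero on $\pi_i$.

By Proposition~\ref{prop:forms}, we may fix an $\bE_1$-algebra structure on $D$ over the $\bE_\infty$-ring $\Lambda=\bS_W\otimes\MU[y]$, with $y$ mapping to $u$. Then $I_n$ maps to zero in $D_*$, and $v_n$ maps to $cu^m$ with $c\in k^\times$ and $dm=p^n-1$.

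\section{Hochschild homology and the Whitehead filtration}

In Section~\ref{sec:center} we compute the center of $D$. We introduce the filtration of $\THH(D)$ in Section~\ref{sec:fil}. In Section~\ref{sec:torsion} we find the classes that will force redshift.

\subsection{The center}\label{sec:center}

Let $Z=\End_{D\otimes D^{\op}}(D)$ be the center of $D$. It is the terminal $\bE_2$-ring over which $D$ is an algebra \cite[\S5.3.1]{HA}, so it receives an $\bE_2$-map from $\Lambda$. It acts on $\THH(D)=D\otimes_{D\otimes D^{\op}}D$.

\begin{prop}\label{prop:center}
The spectra $Z$ and $\THH(D)$ are even. The ring $Z_*$ is a regular Noetherian graded-local ring of dimension $n$ with residue field $D_*$. The $Z_*$-module $\THH_*(D)$ is the injective hull of $D_*$.
\end{prop}

\begin{proof}
Put $L=\MU_*$, $\bar L=L/I_n$ and $C=\pi_*(D\otimes\MU)$. We view $C$ as an $L$-algebra through the right unit. Since $I_n$ is invariant, $C$ is an $\bar L$-algebra. Writing $L=\BP_*[x_j:j\ne p^i-1]$, we have $C=D_*[t_1,t_2,\dots][\eta_Rx_j]$, and the augmentation $C\to D_*$ kills each $t_i$.

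We claim that the cotangent complex $\mathbb L_{C/\bar L}\otimes_CD_*$ vanishes. As $k$ is perfect, it is the cofiber of the map of free $D_*$-modules
\[
D_*\{dv_n,dv_{n+1},\dots;\,dx_j\}\longrightarrow D_*\{du,dt_1,dt_2,\dots;\,d\eta_Rx_j\}.
\]
Here $dv_n$ maps to $cmu^{m-1}du$, and $p\nmid m$. The formula for the right unit \cite[4.3.1]{Rav} gives
\[
\eta_R(v_{n+i})\equiv v_{n+i}+v_nt_i^{p^n}-v_n^{p^i}t_i\pmod{I_n,t_1,\dots,t_{i-1}} .
\]
So $dv_{n+i}$ maps to $-v_n^{p^i}dt_i$ modulo $du,dt_1,\dots,dt_{i-1}$. The map is thus triangular with unit diagonal, which proves the claim.

By the Hochschild--Kostant--Rosenberg filtration, the map of derived Hochschild homologies $\HH(\bar L/L;D_*)\to\HH(C/L;D_*)$ is now an equivalence. So is its $D_*$-linear dual, the multiplicative restriction map on Hochschild cohomology. The Koszul algebra $\bar L\otimes_L^{\mathbb L}D_*$ is exterior on $n$ generators. Therefore
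\begin{equation}\label{eq:HH}
\HH^*(C/L;D_*)\cong D_*[q_0,\dots,q_{n-1}],
\end{equation}
with each $q_i$ in cohomological degree $2$ and even internal degree, and $\HH_*(C/L;D_*)$ is the graded dual module.

Now write $D\otimes D^{\op}=(D\otimes\MU)\otimes_{\MU}D^{\op}$, and filter each of the three rings on the right by $\tau_{\ge2\bullet}$. This gives a filtered ring $R_\bullet$, over which $\tau_{\ge2\bullet}D$ is a left and a right module. The filtered ring $E_\bullet=\End_{R_\bullet}(\tau_{\ge2\bullet}D)$ acts on
\[
H_\bullet=\tau_{\ge2\bullet}D\otimes_{R_\bullet}\tau_{\ge2\bullet}D .
\]
On associated gradeds, this is the action of \eqref{eq:HH} on its dual.

Both filtrations converge. The spectrum $H_f$ is $2f$-connective, and $\colim H_f=\THH(D)$. The filtration $E_\bullet$ is complete because $\tau_{\ge2\bullet}D$ is. The cofiber of $E_f\to Z$ is the spectrum of module maps $\tau_{\ge2\bullet}D\to\tau_{<2(\bullet+f)}D$, which lies in degrees below $2f$ by the bar resolution.

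The two spectral sequences are even, so they collapse. Thus $Z$ and $\THH(D)$ are even, and the commutative ring $Z_*$ is degreewise complete for a filtration with associated graded $D_*[q_0,\dots,q_{n-1}]$. It is therefore regular Noetherian graded-local of dimension $n$. Let $\mathfrak m$ be its maximal ideal. The associated graded shows that $\THH_*(D)$ is $\mathfrak m$-power torsion, and that its $\mathfrak m^s$-torsion has the same length as $Z_*/\mathfrak m^s$. The case $s=1$ embeds it in the injective hull of $D_*$. The remaining cases show that this embedding is onto.
\end{proof}

In particular, $v_n$ is a unit in $Z_*$. We write $B=\tau_{\ge0}Z$. It is an $\bE_2$-ring with $\bE_2$-maps $\MU\to B\to k$.

\subsection{The filtration}\label{sec:fil}

\begin{rec}\label{rec:k}
We use the following facts about $k$; see \cite{HM}, \cite[\S IV.4]{NS} and \cite[\S6]{BMS}. There are isomorphisms
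\[
\THH_*(k)=k[\mu],\qquad \TC^-_*(k)=W[t,\mu]/(t\mu-p),\qquad \TP_*(k)=W[t^{\pm1}],
\]
with $|\mu|=2$ and $|t|=-2$. The Frobenius $\THH(k)\to\THH(k)^{tC_p}$ is the localization at $\mu$, so its fiber lies in degrees $\le-3$. There is an $S^1$-equivariant $\bE_\infty$-map $\bZ\to\THH(k)$, with trivial action on the source. Finally $\K(k)^\wedge_p\simeq\bZ_p$, and the cofiber of the trace $\K(k)^\wedge_p\to\TC(k)$ is $\Sigma^{-1}W/(F-1)W$.
\end{rec}

\begin{rec}
For a filtered $\bE_1$-ring $R_\bullet$, the filtered $S^1$-spectrum $\THH(R_\bullet)$ has associated graded $\THH(\gr R_\bullet)$. It has natural, lax monoidal Frobenius maps
\[
\varphi\colon\THH(R_\bullet)_a\to(\THH(R_\bullet)_{pa})^{tC_p},
\]
which induce the Frobenius of $\THH(\gr R_\bullet)$ \cite[Appendix~A]{AMMN}. The construction uses only the Tate diagonal for Day convolution, and we apply it to filtrations indexed by $\bZ$.
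\end{rec}

\begin{defin}
Let $D_\bullet=\tau_{\ge2d\bullet}D$, and define $A_\bullet$ and $Z_\bullet$ in the same way. For $a\in\bZ$ put
\[
X_a=\THH(D_\bullet)_a,\qquad\gr^a=X_a/X_{a+1}.
\]
\end{defin}

The spectrum $X_a$ is a colimit of $2da$-connective spectra, so it is $2da$-connective. Also $\colim X_a=\THH(D)$. Since $\tau_{\ge2d\bullet}$ is lax symmetric monoidal, $X_\bullet$ is a module over $\THH(Z_\bullet)$. In particular it is a module over $\THH(B)$, placed in filtration $0$.

The graded $B$-algebra $\gr D_\bullet$ lies in the heart of the $t$-structure whose connective objects are $2da$-connective in weight $a$. It is therefore determined by its homotopy ring, and is restricted from the formal $k$-algebra $k[u^{\pm1}]$. So $\THH(B)$ acts on $\gr^a$ through $\THH(k)$, and
\[
\pi_*\gr^a=k[\mu]\{u^a,\ u^{a-1}du\}.
\]
Consequently:
\begin{itemize}
\item Each $\pi_iX_a$ is a $W$-module of finite length. Hence $X_a^{tS^1}\simeq(X_a^{tC_p})^{hS^1}$ by \cite[Lemma~II.4.2]{NS}.
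\item Multiplication by $y$ gives compatible nonequivariant equivalences $\Sigma^{2d}X_a\simeq X_{a+1}$.
\item For $a\ge1$ the map $\THH(A_\bullet)_a\to X_a$ is an equivalence. So there is a cofiber sequence of cyclotomic spectra $X_1\to\THH(A)\to\THH(k)$.
\end{itemize}

\begin{lem}\label{lem:gr}
Let $a\ne0$.
\begin{enumerate}
\item The spectra $(\gr^a)^{hS^1}$ and $(\gr^a)^{tS^1}$ are odd, with homotopy groups of finite length over $W$. The spectra $X_1^{hS^1}$ and $X_1^{tS^1}$ are odd.
\item If $p\nmid a$, then $(\gr^a)^{tC_p}=0$.
\item The fiber of $\varphi\colon\gr^a\to(\gr^{pa})^{tC_p}$ lies in degrees $\le2da-2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $b=|a|$. Let $M=S^{2d}$ if $a>0$ and $M=S^{-2d}$ if $a<0$. The inclusion of the free $\bE_1$-$k$-algebra on $M$, namely $k[u]$ or $k[u^{-1}]$, induces an equivalence on $\THH$ in weights of the same sign as $a$. By the description of $\THH$ of a free algebra \cite{KN}, we get
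\[
\gr^a\simeq\THH(k)\otimes\bigl(S^1_+\wedge_{C_b}M^{\otimes b}\bigr),
\]
and the Frobenius on the second factor is induced from the Tate diagonal of $M^{\otimes b}$. Part (2) follows, because $C_p$ acts freely on $S^1/C_b$ when $p\nmid b$.

The sphere $M^{\otimes b}$ is a virtual complex representation sphere, and $\THH(k)$ is an equivariant $\bZ$-module. So the homotopy groups of $(\gr^a)^{hS^1}$ and $(\gr^a)^{tS^1}$ are $\Sigma^{2da+1}\TC^-_*(k)/(bt)$ and $\Sigma^{2da+1}\TP_*(k)/(bt)$. The claims about $X_1$ follow by passing to the limit along towers that are surjective on homotopy. This proves (1).

For a $C_p$-spectrum $Y$ and a finite spectrum $N$, the map $Y^{tC_p}\otimes N\to(Y\otimes N^{\otimes p})^{tC_p}$ is an equivalence, since both sides are exact in $N$. So the map in (3) is the Frobenius of $\THH(k)$ tensored with a complex having cells in dimensions $2da$ and $2da+1$. Now apply Recollection~\ref{rec:k}.
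\end{proof}

\begin{lem}\label{lem:nilp}
Let $E$ be an $\bE_1$-ring with $E\otimes v_n^{-1}\MU=0$. There is an integer $N>0$ such that, for every $E$-module $M$ and every $a$, the maps
\[
M\otimes X_{a+N}\to M\otimes X_a\qquad\text{and}\qquad(M\otimes X_{a+N})^{tC_p}\to(M\otimes X_a)^{tC_p}
\]
are null.
\end{lem}

\begin{proof}
We have $E\otimes Z=0$, because $v_n$ is a unit in $Z_*$. So the image of $1$ in $\pi_0(E\otimes\THH(Z_\bullet)_{-N})$ vanishes for some $N$. The first map is multiplication by this element. Applying $\varphi$ shows that the image of $1$ in $\pi_0(E\otimes\THH(Z_\bullet)_{-pN})^{tC_p}$ vanishes as well. Replace $N$ by $pN$.
\end{proof}

\begin{lem}\label{lem:residue}
There is a cofiber sequence of cyclotomic spectra $\THH(k)\to\THH(A)\to X_0$ whose first map is the transfer along $A\to k$.
\end{lem}

\begin{proof}
Let $k_\bullet$ be $k$ placed in filtration $0$. It is the cofiber of multiplication by $u$ on $A_\bullet$, so it is a perfect $A_\bullet$-module with $k_\bullet\otimes_{A_\bullet}D_\bullet=0$. Put $E_\bullet=\End_{A_\bullet}(A_\bullet\oplus k_\bullet)$. There are maps of filtered rings
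\[
A_\bullet\times k_\bullet\longrightarrow E_\bullet\longrightarrow D_\bullet,
\]
the second given by base change, and their composite factors through the projection to $A_\bullet$. By Morita invariance, the summand $\THH(A_\bullet)$ of $\THH(A_\bullet\times k_\bullet)$ maps by an equivalence to $\THH(E_\bullet)$. The other summand maps by the transfer. We thus obtain a lift of the transfer to a map
\[
\THH(k_\bullet)\longrightarrow\fib\bigl(\THH(A_\bullet)\to X_\bullet\bigr),
\]
compatible with circle actions and Frobenius maps. We must show that it is an equivalence in filtration $0$.

Both sides vanish in filtration $1$, so we may pass to $\gr^0$. There the construction is the same one for the graded $k$-algebra $k[u]$. We get a $\THH(k)$-linear map between free modules of rank one, generated by $1$ and by $\partial(du/u)$. It suffices to check it after base change to Hochschild homology over $k$, where we may regrade so that $|u|=0$. Then $1$ maps to $\pm\partial(du/u)$. Indeed, the boundary of $u\in\K_1(k[u^{\pm1}])$ is the class of $k[u]/u$, and the Dennis trace of $u$ is $du/u$.
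\end{proof}

In particular, $\gr^0$ is an extension of the cyclotomic spectra $\THH(k)$ and $\Sigma\THH(k)$.

\subsection{Torsion in homotopy orbits}\label{sec:torsion}

By \cite{HS,Dev} there is a finite ring spectrum $V$ of type $n$ with
\[
\MU_*V=\MU_*/J,\qquad J=(p^{e_0},v_1^{e_1},\dots,v_{n-1}^{e_{n-1}}).
\]
Let $\iota\colon\bS\to V$ be its unit.

\begin{prop}\label{prop:torsion}
For every $r$ there are an even integer $i_0$ and an integer $a_0$ with the following property. For all $l\ge0$, with $i=i_0+2dl$ and $a=a_0+l$, the image of
\[
\iota^*\colon[\Sigma^iV,(X_a)_{hS^1}]\longrightarrow\pi_i\THH(D)_{hS^1}
\]
has length at least $r$ over $W$.
\end{prop}

\begin{proof}
Write $X=\THH(D)$. Since $X_*$ is injective over $Z_*$, we have
\[
[V,X]_*=\operatorname{Hom}_{Z_*}(Z_*V,X_*).
\]
The image of this group in $X_*$ is $\operatorname{Hom}_{Z_*}(Z_*/\mathfrak a,X_*)$, where $\mathfrak a=\ker(Z_*\to Z_*V)$. By Matlis duality, the image has the same length as $Z_*/\mathfrak a$. There are two cases.

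\emph{Case 1: $Z_*/\mathfrak a$ has infinite length.} By periodicity, the image of $[\Sigma^{i_0}V,X]$ in $\pi_{i_0}X$ has infinite length over $W$ for some even $i_0$. Since $V$ is finite, the image of $[\Sigma^{i_0}V,X_{a_0}]$ has length at least $r$ for some $a_0$. Multiplying by $y^l$ gives the same statement for $(i,a)$. Finally $\pi_*X\to\pi_*X_{hS^1}$ is injective, because $X$ is even.

\emph{Case 2: $Z_*/\mathfrak a$ has finite length.} As $V$ is a ring, $Z_*V$ is a finitely generated $Z_*/\mathfrak a$-module, so it has finite length. The $\MU$-module $\MU/I_n$ is compact and $L_{n-1}^f$-acyclic, so it lies in the thick subcategory generated by $\MU\otimes V$. Hence $\pi_*(Z\otimes_{\MU}\MU/I_n)$ has finite length. By Nakayama's lemma its support is that of $Z_*/I_n$. So the $n$ generators of $J$ form a system of parameters of $Z_*$. By Proposition~\ref{prop:center} they form a regular sequence, and $Z_*V=Z_*/J$.

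It follows that $[V,X]_*$ is even, nonzero, of finite length in each degree, and injects into $X_*$. Choose $i_0$ with $[\Sigma^{i_0}V,X]\ne0$, and put $s=dr$. For an $S^1$-spectrum $Y$, let $Y^{(s)}=S(\bC^{s+1})_+\wedge_{S^1}Y$. It has a filtration with layers $\Sigma^{2j}Y$ for $0\le j\le s$. By evenness, both maps in
\[
[\Sigma^iV,X^{(s)}]\longrightarrow\pi_iX^{(s)}\longrightarrow\pi_iX_{hS^1}
\]
are injective, and the source has length at least $r$ when $i\equiv i_0\pmod{2d}$.

It remains to lift these classes to $X_a^{(s)}$. The groups $[\Sigma^jV,X/X_b]$ have finite length, and their colimit as $b\to-\infty$ is zero. So we can choose $b_0>b_1>\dots>b_{s+1}$ such that each map
\[
[\Sigma^{i_0-2j}V,X/X_{b_h}]\longrightarrow[\Sigma^{i_0-2j}V,X/X_{b_{h+1}}],\qquad0\le j,h\le s,
\]
is zero. These are nonequivariant conditions, so they persist when $(i_0,b_h)$ is replaced by $(i_0+2dl,b_h+l)$. Put $a_0=b_{s+1}$. By the ghost lemma, $[\Sigma^iV,X^{(s)}]\to[\Sigma^iV,(X/X_a)^{(s)}]$ is zero, as required.
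\end{proof}

\begin{remark}
Angeltveit expects the center of a $2$-periodic Morava K-theory to be finite over Lubin--Tate theory \cite[\S5]{Ang08}, which corresponds to Case 2. We do not need to know which case occurs.
\end{remark}

\section{Periodic homology and negative cyclic homology}

The goal of this section is to identify $L_{n+1}^f\TC(X_0)$ in all but low degrees. In Section~\ref{sec:divide} we express periodic homology modulo $(p,\dots,v_{n+1})$ as a $C_p$-Tate construction. In Section~\ref{sec:vanish} we deduce a vanishing theorem, and in Section~\ref{sec:model} we construct the local model.

\subsection{Dividing $v_{n+1}$ by the Euler class}\label{sec:divide}

Let $P=\BP/(p,v_1,\dots,v_n)$, with an $\bE_1$-$\MU$-algebra structure as in \cite[\S3]{Ang08}. Put $v=v_{n+1}$ and $w=|v|=2p^{n+1}-2$. There is a cofiber sequence
\[
\Sigma^wP\xrightarrow{\ v\ }P\longrightarrow P'\xrightarrow{\ \delta\ }\Sigma^{w+1}P .
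\]
We write $H_*$ for mod $p$ homology. For connective $Y$ we have $P'_{w+1}Y=H_{w+1}Y$, since $\pi_*P'=\bF_p[v_{n+2},\dots]$.

Let $\bar\tau_{n+1}\in H_{w+1}(\bF_p)$ be the conjugate Milnor generator; at $p=2$ this means $\bar\xi_{n+2}$. We use two facts recorded in \cite[\S5]{AnR}. The class $\bar\tau_{n+1}$ lies in the image of $H_*\BP\langle n\rangle$. In $H_*\THH(\bF_p)$, the class $\sigma\bar\tau_{n+1}$ is a unit multiple of the Hurewicz image of $\mu^{p^{n+1}}$, where $\sigma$ is the operator given by the circle action.

\begin{lem}\label{lem:tau}
There is a class $e\in P'_{w+1}B$ with $\delta e=1$ whose image in $H_{w+1}(k)$ is a unit multiple of $\bar\tau_{n+1}$.
\end{lem}

\begin{proof}
Since $v_n$ is a unit in $Z_*$, we have $v=v_nx$ for some $x\in\pi_*B$ of positive degree. So the map $(1,x)\colon\BP\oplus\Sigma^{|x|}\BP\to B$ extends over
\[
U=\cof\bigl((v,-v_n)\colon\Sigma^w\BP\to\BP\oplus\Sigma^{|x|}\BP\bigr).
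\]
The composite $U\to B\to k$ is determined by its effect on $\pi_0$. It therefore factors as $U\to\BP/v\to\BP\langle n\rangle\to\bF_p\to k$. The first map is onto in homology, since $v_n$ and $v$ act as zero on $H_*\BP$. The second is an isomorphism on $H_{w+1}$, by connectivity. So $\bar\tau_{n+1}$ lifts to $H_{w+1}U=P'_{w+1}U$.

The first $k$-invariant of $P$ is the Milnor primitive $Q_{n+1}$ up to a unit, and it pairs nontrivially with $\bar\tau_{n+1}$. Hence $\delta$ sends the lift to a nonzero element of $P_0U=\bF_p$. Rescale and map to $B$.
\end{proof}

\begin{prop}\label{prop:divide}
There are equivalences $(P'\otimes X_a)^{tS^1}\simeq\Sigma^{w+2}(P\otimes X_a)^{tC_p}$, natural in $a\in\bZ$.
\end{prop}

\begin{proof}
Let $R=P\otimes\THH(B)$, with trivial circle action on $P$. The class $e$ is adjoint to an equivariant map $\tilde e\colon\Sigma^{w+1}S^1_+\to R/v$. Since $\delta e=1$, the right square below commutes. We complete it to a map of cofiber sequences of $S^1$-spectra:
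\[
\begin{array}{ccccccc}
S^w&\longrightarrow&S^{w+\bC}&\longrightarrow&\Sigma^{w+1}S^1_+&\longrightarrow&S^{w+1}\\[3pt]
\big\downarrow{\scriptstyle1}&&\big\downarrow{\scriptstyle z}&&\big\downarrow{\scriptstyle\tilde e}&&\big\downarrow{\scriptstyle1}\\[3pt]
\Sigma^wR&\xrightarrow{\ v\ }&R&\longrightarrow&R/v&\xrightarrow{\ \delta\ }&\Sigma^{w+1}R.
\end{array}
\]
The underlying class $z\in\pi_{w+2}R$ maps to $\pm\sigma e$ in $\pi_*(R/v)$. So its image in $H_*\THH(k)$ is a unit multiple of $\mu^{p^{n+1}}$.

Put $M_a=(P\otimes X_a)^{tC_p}$, with its residual circle action. It is an equivariant $R$-module through the Frobenius $R\to R^{tC_p}$. We claim that $z\colon S^{w+\bC}\otimes M_a\to M_a$ is an equivalence.

The Tate construction commutes with limits of towers whose fibers are increasingly connective. So
\[
M_a=\lim_{j,b}\,(\tau_{\le j}P\otimes X_a/X_b)^{tC_p},
\]
and it suffices to treat the layers $(\pi_jP\otimes\gr^b)^{tC_p}$. On these, $R$ acts through the Frobenius $\bF_p\otimes\THH(k)\to(\bF_p\otimes\THH(k))^{tC_p}$. That map sends $\mu$ to a unit, which proves the claim.

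Thus $v\colon\Sigma^wM_a\to M_a$ is identified with the map induced by $S^w\to S^{w+\bC}$. So $(P'\otimes X_a)^{tC_p}\simeq\Sigma^{w+1}S^1_+\otimes M_a$, naturally in $a$. Taking homotopy fixed points gives the result.
\end{proof}

\subsection{Vanishing in the colimit}\label{sec:vanish}

\begin{defin}
Put
\[
\cT^-=\colim_{a\to-\infty}X_a^{hS^1},\qquad\cT^t=\colim_{a\to-\infty}X_a^{tS^1}.
\]
\end{defin}

\begin{thm}\label{thm:vanish}
If $V$ is a finite complex of type at least $n+2$, then $V\otimes\cT^t=0$ and $V\otimes\cT^-=0$.
\end{thm}

\begin{proof}
Consider the exact functor $\Phi(Y)=\colim_a(Y\otimes X_a)^{tS^1}$, and let $I=\fib(\bS_{(p)}\to\BP)$. We first show that $\Phi(V\otimes I^{\otimes s})\to\Phi(V)$ is an equivalence for all $s$.

By Proposition~\ref{prop:divide} and Lemma~\ref{lem:nilp} with $E=P$, the maps $(P'\otimes X_{a+N})^{tS^1}\to(P'\otimes X_a)^{tS^1}$ are null. The spectrum $P'\otimes I^{\otimes s}$ is a sum of shifts of $P'$, with finitely many summands below any given degree. The functor $(-\otimes X_a)^{tS^1}$ turns such a sum into a product, so $\Phi(P'\otimes I^{\otimes s})=0$.

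The elements $p,\dots,v_{n+1}$ act nilpotently on $\BP\otimes V$. So $\BP\otimes V$ is a retract of $\BP/(p^j,\dots,v_{n+1}^j)\otimes V$ for large $j$, and lies in the thick subcategory generated by $P'$. Hence $\Phi(\BP\otimes V\otimes I^{\otimes s})=0$ for all $s$, which gives the asserted equivalence.

We next show that the same map is zero on homotopy for large $s$. For $a\le0$, the $S^1$-spectrum $X_a$ has a filtration with four layers:
\[
X_1,\qquad\THH(k),\qquad\Sigma\THH(k),\qquad X_a/X_0 .
\]
For each layer $Y$, the spectrum $Y^{tS^1}$ is even or odd, by Lemma~\ref{lem:gr} and Recollection~\ref{rec:k}. Since $\Sigma I$ has even cells and finite type, $((\Sigma I)^{\otimes s}\otimes Y)^{tS^1}$ has the same parity as $Y^{tS^1}$. Therefore
\[
(I^{\otimes s+1}\otimes Y)^{tS^1}\longrightarrow(I^{\otimes s}\otimes Y)^{tS^1}
\]
is a map between spectra of opposite parities, and is zero on homotopy. If $V$ has $r$ cells, the ghost lemma shows that $\Phi(V\otimes I^{\otimes4r})\to\Phi(V)$ is zero on homotopy. We conclude that $V\otimes\cT^t=\Phi(V)=0$.

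Now put $F_a=\fib(\varphi\colon X_a\to X_{pa}^{tC_p})$. The fiber of $\varphi\colon\cT^-\to\cT^t$ is $\colim_aF_a^{hS^1}$. Apply Lemma~\ref{lem:nilp} with $E=\End(V)$. By the ghost lemma, $V\otimes F_{a+2N}\to V\otimes F_a$ is zero on homotopy. So $\pi_*(V\otimes F_a)$ injects into $\pi_*(V\otimes F_a/F_{a+2N})$.

By Lemma~\ref{lem:gr}(2) and (3), for $b<0$ the spectrum $F_b/F_{b+1}$ lies in degrees $\le2db-2$. Hence $V\otimes F_a$ is bounded above for $a\ll0$, with a bound that tends to $-\infty$ with $a$. Homotopy fixed points preserve upper bounds. So $V\otimes\colim_aF_a^{hS^1}=0$, and $V\otimes\cT^-=0$.
\end{proof}

\subsection{A local model}\label{sec:model}

Write $\Gamma Y=\fib(Y_{(p)}\to L_{n+1}^fY)$. The functor $\Gamma$ is given by tensoring with a colimit of finite complexes of type at least $n+2$, so it inverts $p$-adic equivalences. If $Y$ is bounded above, then $L_{n+1}^fY$ is its rationalization, and $\Gamma Y=\Sigma^{-1}Y/p^\infty$. In particular, $\Gamma$ preserves upper bounds.

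\begin{thm}\label{thm:model}
The spectrum $\Gamma\TC(X_0)$ lies in degrees $\le-2d-3$.
\end{thm}

\begin{proof}
For $a\le0$ we have $pa\le a$, so we can define
\[
\cT_a=\fib\bigl(\can-\varphi\colon X_a^{hS^1}\to X_{pa}^{tS^1}\bigr),\qquad\cT=\colim_{a\to-\infty}\cT_a .
\]
Then $\cT_0=\TC(X_0)$, and $\Gamma\cT=0$ by Theorem~\ref{thm:vanish}.

Let $a<0$. By Lemma~\ref{lem:gr}(2), the cofiber $\cT_a/\cT_{a+1}$ is the fiber of
\[
\can-\varphi\colon(\gr^a)^{hS^1}\longrightarrow(X_{pa}/X_{pa+p})^{tS^1}\simeq(\gr^{pa})^{tS^1}.
\]
Here $\can$ is null, because $a\ge pa+1$. By Lemma~\ref{lem:gr}(3), $\cT_a/\cT_{a+1}$ lies in degrees $\le2da-2$. So $\cT/\cT_0$ lies in degrees $\le-2d-2$. The result follows from $\Gamma\cT_0\simeq\Sigma^{-1}\Gamma(\cT/\cT_0)$.
\end{proof}

\begin{cor}\label{cor:bounded}
If $V$ is finite of type at least $n+2$, then $V\otimes\TC(X_1)$ and $V\otimes\TC(A)$ are bounded above.
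\end{cor}

\begin{proof}
We have $V\otimes\TC(X_0)\simeq V\otimes\Gamma\TC(X_0)$. The spectra $\TC(X_1)$, $\TC(A)$ and $\TC(X_0)$ differ by shifts of the bounded spectrum $\TC(k)$.
\end{proof}

\section{Algebraic K-theory and topological cyclic homology}

We prove Theorems~\ref{thm:B}, \ref{thm:C}, \ref{thm:A} and~\ref{thm:D}, in that order. Two standard results connect K-theory to the previous sections. The first is the localization sequence
\begin{equation}\label{eq:loc}
\K(k)\longrightarrow\K(A)\longrightarrow\K(D),
\end{equation}
whose first map is the transfer \cite{BM,Bar}. The second is the Dundas--Goodwillie--McCarthy theorem \cite{DGM}, by which the trace is a $p$-adic equivalence
\begin{equation}\label{eq:DGM}
\fib(\K(A)\to\K(k))\longrightarrow\TC(X_1).
\end{equation}
Also, $\K(k)_{(p)}$ is a module over $\K(\bF_p)_{(p)}\simeq\bZ_{(p)}$ \cite{Qui}. It follows that
\begin{equation}\label{eq:Tm}
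T(m)\otimes\K(D)\simeq T(m)\otimes\TC(X_1)\qquad\text{for all }m\ge1 .
\end{equation}

\subsection{Lichtenbaum--Quillen}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:residue}, the trace maps \eqref{eq:loc} to the cofiber sequence $\TC(k)\to\TC(A)\to\TC(X_0)$. Take the three cofibers and apply $\Gamma$, to get a cofiber sequence $Q_k\to Q_A\to Q_D$.

The group $W/(F-1)W$ is $p$-torsion free. By Artin--Schreier--Witt theory, its tensor product with $\bQ_p/\bZ_p$ is $G=H^1_{\textup{\'et}}(k;\bQ_p/\bZ_p)$. So $Q_k\simeq\Sigma^{-2}G$ by Recollection~\ref{rec:k}.

By \eqref{eq:DGM}, base change induces an equivalence $Q_A\to Q_k$. The composite $Q_k\to Q_A\to Q_k$ is induced by the bimodule $k\otimes_Ak$, which is an extension of $k$ and $\Sigma^{2d+1}k$. By additivity this composite is zero. Hence $Q_D$ has homotopy $G$ in degrees $-1$ and $-2$, and no other homotopy.

Theorem~\ref{thm:model} now shows that $\pi_i\Gamma\K(D)=0$ for $i\ge-1$, and that $\pi_{-2}\Gamma\K(D)\cong G$. This proves the first two assertions.

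If $k$ is finite, then $\TC(X_1)$ is bounded below with finite homotopy groups. Indeed, it agrees with $\TC(X_1/X_b)$ in a range that grows with $b$, and Lemma~\ref{lem:gr}(1) applies to the latter. So $\TC(A)$ is fp of type at most $n+1$ by Corollary~\ref{cor:bounded}. The type is exactly $n+1$ by Theorem~\ref{thm:A}, whose proof below does not use this assertion.
\end{proof}

\subsection{Telescope}

\begin{lem}\label{lem:even-tel}
If $Y$ is an even $p$-local spectrum, then $L_m^fY\to L_mY$ is an equivalence for all $m$.
\end{lem}

\begin{proof}
Both localizations are smashing, and the fiber of the map is $L_m^f$-local. So it suffices to show that $T(j)\otimes Y$ is $L_m$-local for $j\le m$. Write $T(j)$ as the telescope of a self-map of a finite complex $V$ with $r$ cells, and let $I=\fib(\bS_{(p)}\to\BP)$.

The maps $I^{\otimes s+1}\otimes Y\to I^{\otimes s}\otimes Y$ are zero on homotopy, by parity. By the ghost lemma, their $r$-fold composites are zero on homotopy after tensoring with $V$, hence also after tensoring with $T(j)$. Therefore
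\[
T(j)\otimes Y\simeq\lim_s\,T(j)\otimes Y\otimes(\bS_{(p)}/I^{\otimes s}).
\]
Each term is a finite extension of $L_m^f$-local $\BP$-modules. These are $L_m$-local, because $L_m^f\BP\simeq L_m\BP$ \cite[\S1]{Hov}. So the limit is $L_m$-local.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By \eqref{eq:loc} and \eqref{eq:DGM}, $\K(D)_{(p)}$ lies in the thick subcategory generated by $X_1^{hS^1}$, $X_1^{tS^1}$ and $\bZ_{(p)}$-modules. The first two are odd, and a $\bZ_{(p)}$-module is the sum of an even and an odd spectrum. Apply Lemma~\ref{lem:even-tel}.
\end{proof}

\subsection{Redshift}

The homotopy groups of $\TC$ are not $W$-modules, since $\can$ is $W$-linear while $\varphi$ is Frobenius-semilinear. We therefore need a substitute for length.

\begin{rec}\label{rec:dim}
If $k$ is finite, define the \emph{dimension} of a finite abelian group $G$ to be $\log_{|k|}|G|$.

If $k$ is infinite, identify a finite length $W$-module $M$ with the functor $k'\mapsto M\otimes_WW(k')$ on perfect $k$-algebras. This functor is the perfection of a commutative algebraic group, whose underlying variety is an affine space of dimension equal to the length of $M$. The construction is exact, and it turns linear and Frobenius-semilinear maps into homomorphisms. Perfections of commutative algebraic groups form an abelian category in which dimension is additive \cite{Ser}. We take kernels and images in that category.

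In both cases the following holds. Suppose $G\to M$ is a homomorphism, and the image of $G(k)$ contains a submodule $U\subset M$. Then $\dim G$ is at least the length of $U$. For finite $k$, where $G(k)$ means $G$, this is counting. For infinite $k$, it holds because $U(k)$ is Zariski dense in $U$.
\end{rec}

Let $V$ be the type $n$ complex of Section~\ref{sec:torsion}, and write $\theta=\can-\varphi$. For $b\ge1$ put
\[
G_b^j=\ker\bigl(\theta\colon[\Sigma^jV,(X_1/X_b)^{hS^1}]\to[\Sigma^jV,(X_1/X_b)^{tS^1}]\bigr).
\]
The source and target have finite length by Lemma~\ref{lem:gr}(1).

\begin{lem}\label{lem:upper}
For fixed $j$, the dimension of $G_b^j$ is bounded independently of $b$.
\end{lem}

\begin{proof}
Choose $c\ge1$ with $2dc>j+\dim V$. We may assume $b\ge c$. For $c\le c'\le b$, the map $\can$ for $X_{c'}/X_b$ is an isomorphism on $[\Sigma^jV,-]$, by the connectivity of homotopy orbits. The map $\varphi$ multiplies filtration by $p$. So $\can^{-1}\varphi$ is nilpotent, and
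\[
\theta'=\can-\varphi\colon[\Sigma^jV,(X_c/X_b)^{hS^1}]\longrightarrow[\Sigma^jV,(X_c/X_b)^{tS^1}]
\]
is an isomorphism.

Consider the long exact sequences for $X_c/X_b\to X_1/X_b\to X_1/X_c$. They show that the kernel of $G_b^j\to G_c^j$ is a quotient of $(\theta')^{-1}(\operatorname{im}\partial)$, where $\partial$ is the boundary map out of $[\Sigma^{j+1}V,(X_1/X_c)^{tS^1}]$. Hence
\[
\dim G_b^j\le\dim G_c^j+\dim\,[\Sigma^{j+1}V,(X_1/X_c)^{tS^1}].\qedhere
\]
\end{proof}

\begin{lem}\label{lem:lower}
For every $r$ there are arbitrarily large $i$, and for each of them some $b$, such that the image of
\[
\iota^*\colon[\Sigma^{i+1}V,\TC(X_1)]\longrightarrow\pi_{i+1}(X_1/X_b)^{hS^1}
\]
contains a $W$-submodule of length at least $r$.
\end{lem}

\begin{proof}
Take $i=i_0+2dl$ and $a=a_0+l$ as in Proposition~\ref{prop:torsion}, and put $b=pa$. For all large $l$ we have $a\ge1$ and
\begin{equation}\label{eq:range}
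i+\dim V+2\le2db .
\end{equation}
Let $U$ be the image of the $W$-linear composite
\[
[\Sigma^iV,(X_a)_{hS^1}]\xrightarrow{\ \iota^*\ }\pi_i(X_1)_{hS^1}\longrightarrow\pi_i(X_1/X_b)_{hS^1}\xrightarrow{\ \Nm\ }\pi_{i+1}(X_1/X_b)^{hS^1}.
\]
The image of the first map has length at least $r$. The second map is an isomorphism by \eqref{eq:range}. The third is injective, because $i$ is even and $(X_1/X_b)^{tS^1}$ is odd. So $U$ has length at least $r$.

Let $x\in[\Sigma^iV,(X_a)_{hS^1}]$. Then $\can(\Nm x)=0$, and $\varphi(\Nm x)$ is a class in $[\Sigma^{i+1}V,X_b^{tS^1}]$. The functor $\TC$ lowers connectivity by at most one \cite[\S2]{CMM}. So \eqref{eq:range} gives $[\Sigma^iV,\TC(X_b)]=0$, and there is a class $x'\in[\Sigma^{i+1}V,X_b^{hS^1}]$ with $\theta x'=\varphi(\Nm x)$.

The class $\Nm x+x'\in[\Sigma^{i+1}V,X_1^{hS^1}]$ is killed by $\theta$, so it lifts to $\TC(X_1)$. It agrees with $\Nm x$ modulo $X_b$. So $U$ lies in the image.
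\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \eqref{eq:Tm} and Corollary~\ref{cor:bounded}, $\K(D)$ is $T(m)$-acyclic for $m\ge n+2$. Suppose for a contradiction that $T(n+1)\otimes\TC(X_1)=0$.

Let $f$ be a $v_n$-self map of $V$, of degree $e>0$, and let $g$ be a $v_{n+1}$-self map of $V/f$. By Corollary~\ref{cor:bounded}, $g$ acts bijectively on $[V/f,\TC(X_1)]_*$ in large degrees. By assumption, every element is killed by a power of $g$. So these groups vanish in large degrees. Hence there is a $j_0$ such that
\[
f^*\colon[\Sigma^jV,\TC(X_1)]\longrightarrow[\Sigma^{j+e}V,\TC(X_1)]
\]
is onto for all $j\ge j_0$.

By Lemma~\ref{lem:upper}, we can choose $r$ larger than $\dim G_b^j$ for all $b$ and all $j_0\le j<j_0+e$. Choose $i\ge j_0$ and $b$ as in Lemma~\ref{lem:lower}. Write $i+1=j+se$ with $j_0\le j<j_0+e$. Every element of $[\Sigma^{i+1}V,\TC(X_1)]$ comes from $[\Sigma^jV,\TC(X_1)]$. So the image of the homomorphism
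\[
G_b^j\subset[\Sigma^jV,(X_1/X_b)^{hS^1}]\xrightarrow{\ \iota^*(f^*)^s\ }\pi_{i+1}(X_1/X_b)^{hS^1}
\]
on $k$-points contains a submodule of length at least $r$. By Recollection~\ref{rec:dim} we get $\dim G_b^j\ge r$, a contradiction.
\end{proof}

\subsection{Redshift for even $\bE_2$-rings}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Suppose that $D$ is an $\bE_1$-$R$-algebra. Then there is an $\bE_2$-map $R\to Z$, so (2) holds by Proposition~\ref{prop:center}. Moreover $\K(D)$ is a module over the ring $\K(R)$, so $L_{T(n+1)}\K(R)\ne0$ by Theorem~\ref{thm:A}.

For (2)$\Rightarrow$(1), we may replace $R$ by the target of any $\bE_2$-map out of it. So assume that $R$ is even and regular at height $n$, with prime $\mathfrak p$. Tensor with the $\bE_2$-ring $\bS[\beta^{\pm1}]$ of \cite{Rot}, where $|\beta|=2$, and localize at the prime generated by $\mathfrak p$. Now $R$ is $2$-periodic, and $\pi_0R$ is local with maximal ideal generated by a regular sequence.

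Let $\kappa$ be the residue field and $k$ its perfection. Choose elements $b_i\in\pi_0R$ lifting a $p$-basis of $\kappa$, so that $k=\kappa[x_i^{1/p^\infty}]/(x_i-b_i)$. Tensor $R$ with the spherical monoid ring $\bS[x_i^{1/p^\infty}]$, and localize at the kernel of the map from $\pi_0$ to $k$. Now $\pi_0R$ is local with residue field $k$. Its maximal ideal is generated by a family $(f_j)_{j\in S}$, consisting of the $x_i-b_i$ and the earlier regular sequence. The Koszul homology of this family is $k$, concentrated in degree zero.

We finish with the Thom spectrum construction of quotients, as in \cite{HL,HW18}. The units $1+f_j$ define a map $\bigvee_SS^2\to B^2\mathrm{GL}_1R$. It extends over $K(\bZ^{\oplus S},2)$, because the latter has even cells and the target has even homotopy. Looping gives an $\bE_1$-map $K(\bZ^{\oplus S},1)\to B\mathrm{GL}_1R$. Its Thom spectrum $D$ is an $\bE_1$-$R$-algebra \cite{ACB}.

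The homotopy orbit spectral sequence for $\pi_*D$ begins with the Koszul homology of $(f_j)$. So $\pi_*R\to\pi_*D$ is the quotient map to $k[\beta^{\pm1}]$. Here $I_n$ vanishes and $v_n$ is a unit. The first fact gives $L_{n-1}^fD=0$, so $V\otimes D\ne0$ for $V$ of type $n$. The second then gives $L_{T(n)}D\ne0$. This proves (1).

Finally, let $R$ be even of height $n$ with $\pi_*R$ regular Noetherian. Since $T(n)\otimes R\ne0$, the ideal $I_n$ is proper in $v_n^{-1}\pi_*R_{(p)}$. So $R$ is regular at height $n$, and $L_{T(n+1)}\K(R)\ne0$. For $m\ge n+2$ we have $L_{T(m)}\K(R)=0$ by \cite{CMNN,LMMT}, because $R$ is $T(m-1)\oplus T(m)$-acyclic.
\end{proof}

\appendix
\section{Forms of Morava K-theory}

We show here that every Morava K-theory has the algebra structure used above. The argument follows the Postnikov induction used for $K(n)$ in \cite{Ang11} and \cite[Appendix~A]{AHW}. The extra variable $y$ makes it work for any period.

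Let $\MU[y]=\bigoplus_{j\ge0}\Sigma^{2dj}\MU$, with the graded $\bE_\infty$-structure it has as a Thom spectrum over $d\mathbb N\times BU$. Put $\Lambda_0=\bS_W\otimes\MU$ and $\Lambda=\bS_W\otimes\MU[y]$.

\begin{prop}\label{prop:forms}
The $\bE_1$-ring $D$ underlies an $\bE_1$-$\Lambda$-algebra, in which $W\to k$ is the reduction map and $y$ maps to $u$. The ideal $I_n$ maps to zero in $D_*$, and $v_n$ maps to a unit.
\end{prop}

\begin{proof}
We construct compatible $\Lambda$-algebra structures on $A_j=\tau_{\le2dj}A$. Passing to the limit and inverting $y$ then gives one on $D$.

Put $N=2d(j+1)$. The map $A_{j+1}\to A_j$ is a square-zero extension by $\Sigma^Nk$. The bimodule structure on $k$ is the standard one, since $\pi_*A$ is commutative. Over a connective $\bE_\infty$-ring $R$, such extensions are classified by the $k$-linear dual of $\THH_{N+2}(A_j/R;k)$, naturally in $R$ \cite[\S7.4.1]{HA}, \cite{DS}. So an $R$-algebra structure on $A_j$ extends to $A_{j+1}$ provided that
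\begin{equation}\label{eq:inj}
\THH_{N+2}(A_j;k)\longrightarrow\THH_{N+2}(A_j/R;k)
\end{equation}
is injective.

First let $j=0$ and $R=\Lambda_0$. Since $k$ is perfect, $\THH_*(\Lambda_0;k)=\THH_*(\MU;k)$, which is exterior on classes of odd degree. These act trivially on $\THH_*(k)$. So the K\"unneth spectral sequence for
\[
\THH(k/\Lambda_0)=\THH(k)\otimes_{\THH(\Lambda_0;k)}k
\]
is even. It shows that $\THH(k/\Lambda_0)$ is even and that $\THH_*(k)$ injects into its homotopy. Thus $A_1$ is a $\Lambda_0$-algebra.

The $\Lambda$-algebra $\tau_{\le2d}(A_1\otimes_{\Lambda_0}\Lambda)$ is a square-zero extension of $k$ by $\Sigma^{2d}k\{u,y\}$. Push it out along the map to $\Sigma^{2d}k\{u\}$ that sends both generators to $u$. The result is equivalent to $A_1$ as an $\bE_1$-ring. So $A_1$ is a $\Lambda$-algebra with $y\mapsto u$.

Now let $j\ge1$ and $R=\Lambda$. Filter $A_j$ by $\tau_{\ge2d\bullet}$ and $\Lambda$ by powers of $y$. The associated graded of $A_j$ is the formal algebra $k[y]/y^{j+1}$. On the first pages of the resulting convergent spectral sequences, \eqref{eq:inj} becomes
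\[
\THH_*(k)\otimes k\{1,dy\}\otimes k\langle\gamma\rangle\longrightarrow\THH_*(k/\Lambda_0)\otimes k\langle\gamma\rangle .
\]
Here $k\langle\gamma\rangle$ is the divided power algebra on the class $\gamma$ of degree $N+2$ that comes from the relation $y^{j+1}$. The map sends $\gamma$ to $\gamma$ and kills the odd class $dy$. So it is injective in even degrees. The target is even, so its spectral sequence collapses. Comparing leading terms shows that \eqref{eq:inj} is injective.

Finally, each $v_i$ acts on the graded field $D_*$ either as zero or invertibly. On $T(n)\otimes D\ne0$, the $v_i$ with $i<n$ act nilpotently and $v_n$ acts invertibly. This gives the last assertion.
\end{proof}

\end{document}
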